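# Widom's conjecture on the eigenvalues of Toeplitz matrices with piecewise analytic symbols

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a complex-valued function on the unit circle that is piecewise analytic but not analytic. We prove that the eigenvalues of the Toeplitz matrices $T_n(f)$ are asymptotically distributed like the values of $f$, as conjectured by Widom. Nothing is assumed about the number, position or order of the break points, or about the curve traced by $f$. Moreover, only $O(\log n)$ eigenvalues stay away from this curve, and Szegő's first limit theorem holds for $|\det T_n(f-\lambda)|$ at almost every $\lambda$, whatever the winding number. The proof combines a Riemann–Hilbert analysis with the Stokes phenomenon and with field automorphisms of $\mathbb C$.

## 1. Introduction and statement of the main results

Throughout, $\mathbb T$ is the unit circle. Subscripts $+$ and $-$ mark boundary values from the left and from the right of an oriented arc, and $E_{12},E_{21}$ are $2\times2$ matrix units. We write $O(n^{-\infty})$ for a quantity that is $O(n^{-M})$ for every $M$.

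For a bounded function $f$ on $\mathbb T$ with Fourier coefficients $\hat f_j$, put
$$
T_n(f)=(\hat f_{j-k})_{j,k=0}^{n-1},\qquad \mathcal D_n(\lambda)=\det T_n(f-\lambda),\qquad
G(\lambda)=\exp\int_0^{2\pi}\log|f(e^{i\theta})-\lambda|\,\frac{d\theta}{2\pi}.
$$
The eigenvalues $\lambda_{n,1},\dots,\lambda_{n,n}$ of $T_n(f)$ are *canonically distributed* if, for every continuous $\phi$ on $\mathbb C$,
$$
\lim_{n\to\infty}\frac1n\sum_{j=1}^n\phi(\lambda_{n,j})=\int_0^{2\pi}\phi(f(e^{i\theta}))\,\frac{d\theta}{2\pi}.
$$

Szegő proved this for real $f$. It fails for $f(z)=z$, and typically for Laurent polynomials [13]. Widom [15] conjectured that it holds unless $f$ extends analytically to an annulus having $\mathbb T$ as a boundary component. Canonical distribution is known when the range of $f$ has empty interior and does not separate the plane [14]. It is also known for certain other classes, notably piecewise smooth symbols with a single singular point [15, 16, 1, 8]. For symbols with several jumps, the Fisher–Hartwig asymptotics of [4] express the leading term of $\mathcal D_n(\lambda)$ as a finite sum. They decide the question when this sum is known not to degenerate.

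The obstacle is cancellation between singular points. Martínez-Finkelshtein, McLaughlin and Saff [10] showed that, inside the disc, the polynomials orthogonal with respect to a weight with algebraic singularities behave like a sum with one oscillating term per singularity. The coefficients of that sum are given by the scattering function of the weight. Similar sums govern $\mathcal D_n(\lambda)$ when $f$ winds around $\lambda$, and they can cancel to all orders for an open set of $\lambda$. For instance, if $f(z)=z^{-1}(1+z^2)^{1/2}$, then $\pm\mathcal D_n(\lambda)$ is the $n$th Taylor coefficient of $1/(\sqrt{1+z^2}-\lambda z)$, so that
$$
\mathcal D_{2j+1}(\lambda)=-\lambda(\lambda^2-1)^j .
$$
This is the lemniscate example from the theory of Faber polynomials [11]. Its symbol extends to the punctured disc, so it is consistent with the conjecture. We show that such cancellation never occurs for piecewise analytic symbols with a break point.

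We call $f$ *piecewise analytic* if there is a finite set $\mathcal A=\{a_1,\dots,a_m\}\subset\mathbb T$ such that, on each arc of $\mathbb T\setminus\mathcal A$, the function $f(e^{i\theta})$ is analytic in $\theta$ up to and including the endpoints. Near $a_k$ we use the coordinate $s$ given by $z=a_ke^s$. There are then germs $f_k^\pm(s)$, holomorphic at $0$, with
$$
f(a_ke^{i\theta})=f_k^\pm(i\theta)\quad\text{for small }\pm\theta>0 .
$$
We keep only true *break points*, those with $f_k^+\not\equiv f_k^-$. The break may be a jump of $f$ or of any derivative. A break point prevents analytic extension to either side of $\mathbb T$, so for this class Widom's hypothesis says exactly that $m\ge1$.

From now on $f$ is piecewise analytic with $m\geq1$. We denote by $\Sigma$ the closure of $f(\mathbb T\setminus\mathcal A)$, and put $\mathcal V=\{f_k^\pm(0):1\le k\le m\}$.

**Theorem 1.** *The eigenvalues of $T_n(f)$ are canonically distributed.*

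This follows from an estimate for the determinants.

**Theorem 2.** *For every closed disc $K\subset\mathbb C\setminus\Sigma$ there is a constant $C$ such that*
$$
n^{-C}\le\max_{\lambda\in K}\frac{|\mathcal D_n(\lambda)|}{G(\lambda)^n}\le n^{C},\qquad n\ge2 .
$$

Its first consequence is a counterpart of the bound on spurious zeros in [10].

**Corollary 1.** *A closed set disjoint from $\Sigma$ contains $O(\log n)$ eigenvalues of $T_n(f)$.*

**Corollary 2.** *For all $\lambda\in\mathbb C\setminus\Sigma$ outside a set of Hausdorff dimension zero,*
$$
\log|\mathcal D_n(\lambda)|=n\log G(\lambda)+O(\log^2n).
$$

*Remark 1.* The order $\log n$ in Corollary 1 is attained by symbols taking two real values [5].

*Remark 2.* The lower bound in Theorem 2 is proved by contradiction, and we obtain no value for $C$. Symbols with branch points on $\mathbb T$, or with pieces that are merely smooth, are not covered.

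Section 2 introduces the Szegő and scattering functions of $f-\lambda$. In Section 3 we show that, if Theorem 2 fails, then a determinant $F_\kappa$ is negligible along a sequence of $n$. Here $\kappa$ is a winding number, and $F_0=1$. In Section 4 this is turned into an identity of formal series. Automorphisms of $\mathbb C$ carry the identity to values of $\lambda$ near $\mathcal V$, where the Stokes phenomenon produces new identities with other values of $\kappa$. We eventually reach $\kappa=0$, a contradiction.

## 2. Szegő and scattering functions for $f-\lambda$

We begin with two a priori bounds. A *chord* is a segment $[f_k^-(0),f_k^+(0)]$.

**Lemma 1.** *The upper bound in Theorem 2 holds. Suppose that $K$ also avoids the chords, and that $\max_K|\mathcal D_n|/G^n=O(n^{-\infty})$ along a sequence. Then the smallest singular value of $T_n(f-\lambda)$ is $O(n^{-\infty})$ along this sequence, uniformly on $K$.*

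*Proof.* Let $V$ be piecewise smooth, with all jumps of $\operatorname{Im}V$ smaller than $\pi$ in modulus. For $0\le t\le1$, the range of $e^{tV}$, with its jumps filled in by segments, avoids $0$ and has winding number $0$. By the finite section theorem for piecewise continuous symbols [3], $\|T_n(e^{tV})^{-1}\|$ is then bounded for large $n$. By compactness the bound is uniform in $t$.

The matrix $T_n(e^{tV}V)-T_n(e^{tV})T_n(V)$ is a product of two operators of Hilbert–Schmidt norm $O(\sqrt{\log n})$, because the Fourier coefficients involved are $O(1/|j|)$. Integrating
$$
\frac d{dt}\log\det T_n(e^{tV})=\operatorname{tr}\,T_n(e^{tV})^{-1}T_n(e^{tV}V)
$$
therefore gives
$$
\log\det T_n(e^V)=n\hat V_0+O(\log n).\tag{2.1}
$$
This holds uniformly in $\lambda\in K$ in both applications below.

The upper bound follows from (2.1) and $|\mathcal D_n|^2\le\det T_n(|f-\lambda|^2)$. Off the chords we can write $f-\lambda=z^je^V$ with $V$ as above, and $T_{n-|j|}(e^V)$ is a submatrix of $T_n(f-\lambda)$. So the product of the $n-|j|$ largest singular values of $T_n(f-\lambda)$ is at least $n^{-C}G^n$. This gives the second assertion. $\square$

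Fix $\delta\in(0,1/2)$ so small that:

- all $f_k^\pm$ are holomorphic for $|s|\le4\delta$, and these neighborhoods of the points $a_k$ are disjoint;
- no non-constant $f_k^\pm$ takes a value from $\mathcal V$ in $0<|s|\le\delta$.

Let $\mathcal B_k=\{a_ke^s:|s|<3\delta\}$ and $\mathcal C_k=\partial\mathcal B_k$.

We regard $\lambda$ as a point of the universal cover $\mathcal U$ of $\mathbb C\setminus\mathcal V$, on which we fix one branch of $\log(v-\lambda)$ for each $v\in\mathcal V$. These branches define, for small $s$,
$$
\beta_k(s)=\frac{\log(f_k^-(s)-\lambda)-\log(f_k^+(s)-\lambda)}{2\pi i},\qquad b_k=\beta_k(0),\qquad
\rho_k=e^{2\pi i\beta_k}=\frac{f_k^--\lambda}{f_k^+-\lambda}.
$$
Thus $b_k=0$ if $f$ is continuous at $a_k$, and $b_k\notin\mathbb Z$ otherwise. We do not restrict $\operatorname{Re}b_k$ to a strip.

Let $\lambda\notin\Sigma$. For a counterclockwise arc $I$ of $\mathbb T\setminus\mathcal A$ on which $f$ runs from $v'$ to $v''$, define integers
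$$
\kappa_I=\frac1{2\pi i}\Big(\int_I\frac{df}{f-\lambda}-\log(v''-\lambda)+\log(v'-\lambda)\Big),\qquad \kappa(\lambda)=\sum_I\kappa_I.\tag{2.2}
$$
There is a branch $V$ of $\log(z^{-\kappa}(f-\lambda))$ on $\mathbb T\setminus\mathcal A$ with jump $-2\pi ib_k$ at each $a_k$. Let $\mathcal CV(z)=\frac1{2\pi i}\int_{\mathbb T}\frac{V(x)dx}{x-z}$. The interior and exterior *Szegő functions* are $D_{\rm i}=e^{\mathcal CV}$ for $|z|<1$ and $D_{\rm e}=z^{-\kappa}e^{\mathcal CV}$ for $|z|>1$. They continue across $\mathbb T\setminus\mathcal A$ and satisfy
$$
D_{\rm i}/D_{\rm e}=f-\lambda.\tag{2.3}
$$

Near $a_k$, the functions $D_{\rm i}$ and $D_{\rm e}$ equal $(-s)^{\beta_k(s)}$ and $s^{\beta_k(s)}$, respectively, times non-vanishing holomorphic functions. As in [10], the *scattering function* is $S=D_{\rm i}D_{\rm e}$. Locally,
$$
S=s^{\beta_k(s)}(-s)^{\beta_k(s)}e^{h_k(s)},
$$
with $h_k$ holomorphic at $0$. Its jumps on the real $s$-axis are
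$$
\begin{aligned}
\omega_k^{\rm i}&=S_+-S_-=2i\sin(\pi\beta_k)\,(-s)^{2\beta_k}e^{h_k}, && s<0,\\
\omega_k^{\rm e}&=S_+^{-1}-S_-^{-1}=2i\sin(\pi\beta_k)\,s^{-2\beta_k}e^{-h_k}, && s>0.
\end{aligned}\tag{2.4}
$$

We call the germs $(\beta_k,e^{h_k})_{k=1}^m$ the *data* of $\lambda$. If $r$ is a rational function with no zeros or poles in $\mathcal A$, the data *twisted by* $r$ are $(\beta_k,r^{-2}e^{h_k})$.

By (2.3), $D_{\rm i}$ and $D_{\rm e}$ continue meromorphically to the universal cover of $0<|s|\le\delta$, and one turn multiplies them by $\rho_k$. So the functions (2.4) for twisted data also continue meromorphically. Their poles lie over the zeros of $f_k^\pm-\lambda$ and the zeros and poles of $r$.

**Lemma 2.** *Near every point of $\mathcal U$ there are data, holomorphic in $\lambda$, which for $\lambda\notin\Sigma$ are a twist of the data of $\lambda$.*

*Proof.* At the given point, $f-\lambda$ has finitely many zeros on $\mathbb T$, all away from $\mathcal A$. Indent $\mathbb T$ around them and define $D^*_{\rm i},D^*_{\rm e}$ using the indented curve. By (2.3), the quotients $D_{\rm i}/D_{\rm i}^*$ and $D_{\rm e}/D_{\rm e}^*$ continue each other meromorphically. They are bounded above and below near $\mathcal A$, so they define a rational function $r$ with $S^*=r^{-2}S$. $\square$

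## 3. Riemann–Hilbert analysis for Toeplitz matrices

### 3.1. Global analysis

The following transformation is the opening of lenses used in [10], carried out with a cutoff. Take $\varepsilon<\delta/2$ so small that the data are holomorphic for $|s|\le2\varepsilon$, and that $f-\lambda$ continues without zeros to the annulus $|\log|z||\le\varepsilon$ cut along the radii through $\mathcal A$. Let $\chi$ be smooth, equal to $1$ on $[0,\varepsilon/2]$ and to $0$ on $[\varepsilon,\infty)$.

For a polynomial $p$ of degree less than $n$, write
$$
(f-\lambda)p=g_{\rm e}+q+z^ng_{\rm i},\qquad q=T_n(f-\lambda)p,
$$
where $g_{\rm i}\in H^2$ and $g_{\rm e}$ has only negative frequencies. With $\chi=\chi(|\log|z||)$, define a row vector $\Phi=(A,B)$ by
$$
\begin{aligned}
B&=g_{\rm i}/D_{\rm i}, & A&=D_{\rm i}\,p-\chi z^nSB, && |z|<1,\\
A&=D_{\rm e}\,g_{\rm e}, & B&=z^{-n}p/D_{\rm e}-\chi z^{-n}A/S, && |z|>1.
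\end{aligned}\tag{3.1}
$$
Then
$$
\Phi_+-\Phi_-=(D_{\rm e}\,q,\,-z^{-n}q/D_{\rm i})\quad\text{on }\mathbb T,\tag{3.2}
$$
$$
\Phi=\big(O(z^{-\kappa-1}),\,O(z^{\kappa-1})\big)\quad\text{at }\infty.\tag{3.3}
$$
On the radial cuts, $A$ jumps by $-\chi z^n\omega^{\rm i}_kB$ for $s<0$, and $B$ jumps by $-\chi z^{-n}\omega_k^{\rm e}A$ for $s>0$.

The number $n$ enters these jumps in three ways, which we separate. Take arbitrary data with $b_k\notin\mathbb Z\setminus\{0\}$, complex parameters $\hbar$ and $L$, and $Z\in(\mathbb C^*)^m$. Put $\zeta=s/\hbar$ and
$$
\begin{aligned}
w_k^{\rm i}&=2i\sin(\pi\beta_k)\,Z_k\,(-\zeta)^{2\beta_k}\,e^{h_k-2L(\beta_k-b_k)+\zeta},\\
w_k^{\rm e}&=2i\sin(\pi\beta_k)\,Z_k^{-1}\zeta^{-2\beta_k}\,e^{-h_k+2L(\beta_k-b_k)-\zeta},
\end{aligned}
$$
where $\beta_k$ and $h_k$ are evaluated at $s$. These reduce to $z^n\omega_k^{\rm i}$ and $z^{-n}\omega_k^{\rm e}$ when
$$
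\hbar=1/n,\qquad L=\log n,\qquad Z_k=a_k^n\,n^{-2b_k}.\tag{3.4}
$$

We seek a $2\times2$ matrix $R(z)$ with the following properties.

**(R1)** $R$ is holomorphic off the cuts $\{\zeta\in\mathbb R,\ |s|\le\varepsilon\}$ at the points $a_k$, and $R(\infty)=I$.

**(R2)** With the cuts oriented by increasing $\zeta$,
$$
R_+=R_-\big(I-\chi(|s|)w_k^{\rm i}E_{21}\big)\ \ (\zeta<0),\qquad R_+=R_-\big(I-\chi(|s|)w_k^{\rm e}E_{12}\big)\ \ (\zeta>0).
$$

**(R3)** At $a_k$, the first column of $R$ is $O(|s|^{\operatorname{Re}b_k}\log|s|)$ and the second is $O(|s|^{-\operatorname{Re}b_k}\log|s|)$.

By Liouville's theorem, a solution has determinant $1$ and is unique.

### 3.2. Local analysis

We use the confluent hypergeometric parametrix, as in [6, 4]. Let $U_a(\zeta)=\zeta^aU(a,1,\zeta)$, where $U$ is Tricomi's function. It is $O(|\zeta|^{\operatorname{Re}a}\log|\zeta|)$ at $0$. For $|\arg\zeta|\le\pi$ it has an expansion at $\infty$ in powers of $1/\zeta$, with leading term $1$. The connection formula [12, 13.2.41] gives, for $x>0$,
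$$
U_a(xe^{i\pi})-U_a(xe^{-i\pi})=\frac{2\pi i}{\Gamma(a)^2}\,x^{2a-1}e^{-x}U_{1-a}(x).
$$
It follows that
$$
\Psi(b;\zeta)=\begin{pmatrix}U_b(\zeta)&\dfrac{\Gamma(1-b)}{\Gamma(b)}\dfrac{U_{1-b}(-\zeta)}{\zeta}\\[2mm]
-\dfrac{\Gamma(1+b)}{\Gamma(-b)}\dfrac{U_{1+b}(\zeta)}{\zeta}&U_{-b}(-\zeta)\end{pmatrix}
$$
satisfies (R2) and (R3) on the whole real $\zeta$-axis when $\beta\equiv b$, $h\equiv0$, $Z=1$ and $\chi\equiv1$. Note that $\Psi(0;\cdot)=I$.

A *polynomial in the data* will mean a polynomial over $\mathbb Q(a_1,\dots,a_m)$ in the Taylor coefficients of $\beta_k$ and $e^{\pm h_k}$, and in the values at $b_k$ of a fixed countable family of functions. These functions are holomorphic on $\mathbb C\setminus\mathbb Z$ and are also defined at $0$.

**Proposition 1.** *For small $\hbar$ and $|L|\le|\hbar|^{-1/4}$ there is a matrix $P_k$, holomorphic in the $s$-plane off the cut, which satisfies (R2) and (R3) at $a_k$ and equals $I$ at $s=\infty$. It depends on $Z_k$ through conjugation by $\operatorname{diag}(Z_k,1)$. For $Z_k=1$:*

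1. *Uniformly for $|s|\ge2\varepsilon$,*
$$P_k=I+\sum_{j=1}^{J-1}\hbar^jP_{k,j}+O\big(|\hbar|^J(1+|L|)^J\big),$$
*where $P_{k,j}$ is a polynomial in $1/s$, in the data, and in $L$ (of degree at most $j$).*
2. *The bounds (R3), with $1+|\log|s||$ in place of the logarithm, hold throughout $\mathcal B_k$ with constants $O(|\hbar|^{-C})$.*
3. *$P_k$ is holomorphic in $L$, and $\partial P_k/\partial\bar\hbar=O(e^{-c/|\hbar|})$ for $|s|\ge2\varepsilon$.*

*Proof.* By conjugation we may assume $h_k(0)=0$. Put $P_k=X_k\Psi(b_k;\zeta)$. On $\zeta<0$ the jump matrix of $X_k$ is
$$
I-\big(\chi w_k^{\rm i}-w_k^{\rm i}|_{\hbar=0}\big)\Psi E_{21}\Psi^{-1},
$$
and there is a similar formula on $\zeta>0$. Only the second column of $\Psi$ enters here, so the powers $(-\zeta)^{\pm2b_k}$ cancel. The jump therefore differs from $I$ by
$$
O\big(|\hbar|(1+|L|)\,|\zeta|\,(1+|\log|\zeta||)^3e^{-|\zeta|/2}\big),
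$$
and the difference is small in $L^2$ and in Hölder norm. Hence $X_k$ exists, is bounded, and is given by a Neumann series. This proves 2.

Now expand the jump by Taylor's formula in $\hbar$ at fixed $\zeta$ and $L$, and expand the Cauchy kernel in powers of $1/\zeta=\hbar/s$. The region where $\chi\ne1$ contributes exponentially small terms. This gives 1. The iterated integrals that occur, together with the coefficients of $\Psi$, form the countable family of functions of $b_k$.

At fixed $\zeta$, the jump depends non-holomorphically on $\hbar$ only through $\chi(|\hbar\zeta|)$. This factor varies only where $|\zeta|\ge\varepsilon/(2|\hbar|)$, which gives 3. $\square$

### 3.3. Final transformation

Put $R=XP_k$ in $\mathcal B_k$ and $R=X$ elsewhere. Then $X$ has only the jumps $P_k^{\pm1}$ on the circles $\mathcal C_k$. For $|Z_k|^{\pm1}\le|\hbar|^{-1/4}$ this is a small norm problem. Evaluating its Neumann series by residues, we obtain the following.

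**Proposition 2.** *For small $\hbar$ and $|L|,|Z_k|^{\pm1}\le|\hbar|^{-1/4}$, problem (R1)–(R3) is solvable. Outside the discs $|s|<2\varepsilon$, the solution is holomorphic in $(L,Z)$ and satisfies $\partial R/\partial\bar\hbar=O(e^{-c/|\hbar|})$. There it has an expansion*
$$
R=I+\sum_{j=1}^{J-1}\hbar^jR_j+O(|\hbar|^{J/2}),
$$
*where $R_j$ is a polynomial in $L$ and $Z^{\pm1}$ that does not depend on $\chi$. The Laurent coefficients of $R_j$ at $\infty$ are polynomials in $L$, $Z^{\pm1}$ and the data.*

Let $\kappa\in\mathbb Z$, and let $\Phi$ be a row vector that is $O(z^{|\kappa|-1})$ at $\infty$. Let $\mathcal L_\kappa\Phi\in\mathbb C^{2|\kappa|}$ list the coefficients of $z^{|\kappa|-1},\dots,z^{-|\kappa|}$ in the first component of $\Phi$ if $\kappa>0$, and in the second if $\kappa<0$. Thus (3.3) means $\mathcal L_\kappa\Phi=0$. Define
$$
F_\kappa(\hbar,L,Z)=\det\big(\mathbf p\mapsto\mathcal L_\kappa(\mathbf pR)\big),
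$$
where $\mathbf p$ runs over polynomial row vectors of degree less than $|\kappa|$. In particular $F_0=1$.

**Proposition 3.** *Suppose the lower bound in Theorem 2 fails. Then there are a disc $K$ disjoint from $\Sigma$ and an infinite set $\mathcal N\subset\mathbb N$ such that, for the data of every $\lambda\in K$ and for $\kappa=\kappa(\lambda)$,*
$$
F_\kappa(1/n,\log n,u_n)=O(n^{-\infty}),\qquad n\in\mathcal N,\quad u_n=(a_1^n,\dots,a_m^n).
$$

*Proof.* Choose $K$ and $\mathcal N$ with $\max_K|\mathcal D_n|/G^n=O(n^{-\infty})$ on $\mathcal N$. Shrink $K$ so that it avoids the chords, and lift it to $\mathcal U$. In this proof $\hbar=1/n$, $L=\log n$ and $n\in\mathcal N$, and all estimates are uniform on $K$.

*Step 1: a determinant defined for all $Z$.* The values (3.4) of $Z$ may lie outside the range of Proposition 2, so we need a substitute for $F_\kappa$.

Let $\mathcal H$ be the space of row vectors that are holomorphic outside the discs $\mathcal B_k$, have $L^2$ boundary values, and are $O(z^{|\kappa|-1})$ at $\infty$. Let $\Pi_k$ be the projection of $L^2(\mathcal C_k)$ onto the negative powers of $s$. We identify $\Phi\in\mathcal H$ with the collection formed by the $\Pi_k\Phi$ and the polynomial part of $\Phi$ at $\infty$; this is an isomorphism. Put
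$$
\mathcal M\Phi=\Big(\big(\Pi_k(\Phi P_k^{-1})P_k\big)_{k=1}^m,\ \mathcal L_\kappa\Phi\Big).
$$
We have
$$
\Pi_k(\Phi P_k^{-1})P_k=\Pi_k\Phi+\Pi_k\big((\Phi-\Pi_k\Phi)P_k^{-1}\big)P_k .
$$
So $\mathcal M=I+\mathcal K$ with $\mathcal K$ of trace class. By Proposition 1, $\mathcal K$ has an expansion in powers of $\hbar$ in trace norm. Its coefficients have finite rank and are polynomials in $L$, of degree at most one in $Z^{\pm1}$. Let $\tau(Z)=\det\mathcal M$, and let $\tau^J(Z)$ be the determinant obtained by truncating $\mathcal K$ after $\hbar^J$. The latter is a polynomial in $\hbar$, $L$ and $Z^{\pm1}$, with coefficients holomorphic in $\lambda$.

Suppose $|Z_k|^{\pm1}\le n^C$. Then $\mathcal K$ is the sum of an operator of bounded rank and polynomially bounded norm, and an operator of trace norm at most $1$. The product $\prod_j(1+s_j(\mathcal K))$ over its singular values is therefore polynomially bounded. Consequently
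$$
\|\tau\mathcal M^{-1}\|\le n^{C'},\qquad \tau-\tau^J=O(n^{C'-J}),\tag{3.5}
$$
with $C'$ independent of $J$.

For $|Z_k|=1$, the first $m$ components of $\mathcal M\Phi$ vanish exactly when $\Phi=\mathbf pR$. Taking a Schur complement gives
$$
\tau=(1+o(1))F_\kappa\qquad(|Z_k|=1).\tag{3.6}
$$

*Step 2: $\tau=O(n^{-\infty})$ at the values (3.4).* By Lemma 1 there is a polynomial $p$ with $\|p\|_2=1$ and $q=O(n^{-\infty})$. Form $\Phi$ by (3.1). Put $Y=\Phi P_k^{-1}$ in $\mathcal B_k$ and $Y=\Phi$ elsewhere.

The function $Y$ has no jump on the radial cuts and is $O(\log^2|s|)$ at $a_k$. Off the circles $\mathcal C_k$, its $\bar\partial$-derivative has two parts. The first is a jump on $\mathbb T$, which is $O(n^{-\infty})$ in $L^2$ by (3.2) and Proposition 1. The second is an exponentially small function supported where $\chi'\ne0$.

Subtract from $Y$ the Cauchy transform of these two parts, and restrict the result to the exterior of the discs. This gives $\tilde\Phi\in\mathcal H$ with $\mathcal M\tilde\Phi=O(n^{-\infty})$. Moreover $\|Y_\pm\|_{L^2(\mathbb T)}\le n^C\|\tilde\Phi\|+O(n^{-\infty})$. Since $p=(A+z^nSB)/D_{\rm i}$ on the inner side of $\mathbb T$,
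$$
n^{-1/2}\le\|p\|_{L^1}\le n^{C}\|\tilde\Phi\|+O(n^{-\infty}).
$$
Together with (3.5), this proves the claim.

*Step 3: removal of the factors $n^{-2b_k}$.* Group the monomials $Z^\nu$ of $\tau^J$ according to the function $\gamma(\lambda)=\sum_k\nu_kb_k(\lambda)$. At the values (3.4),
$$
\tau^J=\sum_\gamma n^{-2\gamma(\lambda)}\tau^J_\gamma(n,\lambda)=O(n^{C'-J}),
$$
whereas $\tau^J(u_n)=\sum_\gamma\tau_\gamma^J(n,\lambda)$.

Each $\gamma$ is a linear combination of the functions $\log(v-\lambda)$, so distinct $\gamma$ have distinct derivatives. Choose an interior point $\lambda_1$ of $K$ at which these countably many derivatives all differ. For fixed $J$, the functions $\tau_\gamma^J(n,\cdot)$ lie in one finite-dimensional space. Take a basis $\phi_i$ of this space with distinct orders of vanishing $o_i$ at $\lambda_1$.

With $\lambda=\lambda_1+x/L$, the functions $L^{o_i}\phi_i(\lambda)\,n^{2\gamma(\lambda_1)-2\gamma(\lambda)}$ converge on $|x|\le1$ to nonzero multiples of $x^{o_i}e^{-2\gamma'(\lambda_1)x}$. These limits are linearly independent. Hence
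$$
\tau^J_\gamma=O\big(n^{C'+1-J+2\operatorname{Re}\gamma(\lambda_1)}\big).
$$

Fix $M$. Only finitely many $\gamma$ occur in $\tau^M$, and $\tau^J\equiv\tau^M$ modulo $\hbar^{M+1}$ for $J\geq M$. Taking $J$ large, we get $\tau^M_\gamma=O(n^{-M})$ for each of these $\gamma$. So $\tau(u_n)=O(n^{-M})$, and (3.6) completes the proof. $\square$

## 4. Asymptotic analysis

Until Theorem 2 is proved, we assume that its lower bound fails, and we take $K$ and $\mathcal N$ from Proposition 3. A hat now denotes the formal series in $\hbar$ of a function.

### 4.1. A formal identity

The set $\mathcal N$ may be very sparse, and we have no control over the phases $u_n$. We replace them by a formal series. Let $\Bbbk$ be the field of algebraic functions of $L$, represented by their Puiseux expansions at $L=+\infty$.

**Lemma 3.** *There are $l\in\mathbb N$ and units $\hat Z_1,\dots,\hat Z_m$ of $\Bbbk[[\hbar^{1/l}]]$ such that $\hat F_{\kappa(\lambda)}(\hbar,L,\hat Z)=0$ for the data of every $\lambda\in K$.*

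*Moreover, on a region $|L|>L_0$, $|\arg L|<1$, $0<|\hbar|<|L|^{-C_0}$ there is a function $Z(\hbar,L)$, smooth in $\hbar^{1/l}$ and holomorphic in $L$, such that for some $\delta_1>0$*
$$
|Z_k|^{\pm1}\le|L|^C,\qquad |\partial Z/\partial\bar\hbar|\le e^{-\delta_1/|\hbar|}.
$$
*The coefficients of $\hat Z$ are holomorphic for these $L$, and $Z\sim\hat Z$ as $\hbar\to0$ with $L=O(\log(1/|\hbar|))$.*

*Proof.* The series $\hat F_\kappa$, $\lambda\in K$, belong to $\mathbb C(L)[Z^{\pm1}][[\hbar]][1/\hbar]$. This is the affinoid algebra of the unit torus over the complete field $\mathbb C(L)((\hbar))$.

They generate a proper ideal. Otherwise some $\hbar^M$ would be a finite combination of them with power series coefficients. Truncating this relation after $\hbar^M$ and evaluating at $(1/n,\log n,u_n)$, $n\in\mathcal N$, would give $n^{-M}=O(n^{-M-1/2})$.

The residue field of a maximal ideal of an affinoid algebra is a finite extension of the base field [2, §6.1.2]. By Puiseux's theorem, such an extension embeds in $\mathbb K=\Bbbk((x))$ with $x=\hbar^{1/l}$. So our series have a common zero whose coordinates are units of $\Bbbk[[x]]$.

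We next find a nondegenerate system defining such a zero, by an argument of Wilkie [17]. Let $\mathcal R$ be the algebra generated over $\Bbbk[x^{\pm1},Z^{\pm1}]$ by our series and all their $Z$-derivatives. Choose a common zero $\hat Z$ as above, and $Q_1,\dots,Q_j\in\mathcal R$ that vanish at $\hat Z$ and have independent differentials there, with $j$ maximal over all choices.

Suppose $j<m$. Near $\hat Z$ the equations $Q_i=0$ define a $\mathbb K$-analytic manifold, on which $m-j$ of the $Z_k$ are coordinates. By Cramer's rule, its tangent spaces are spanned by vector fields with coefficients in $\mathcal R$. If one of our series did not vanish identically on this manifold near $\hat Z$, repeated application of these fields would produce an element of $\mathcal R$ that vanishes at $\hat Z$ and has a nonzero tangential derivative there. That contradicts maximality. So the manifold consists locally of common zeros. Move along it until one free coordinate is a polynomial in $x$. This supplies a further independent equation, again contradicting maximality. Hence $j=m$.

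Let $\mathsf M$ be a sufficiently long truncation of the inverse Jacobian of $Q=(Q_1,\dots,Q_m)$ at $\hat Z$. Let $Z^0$ be the truncation of $\hat Z$ after $x^J$, with $J$ large. Then formally
$$
x^{-J}\,\mathsf M\,Q(Z^0+x^JW)=W+O(x).
$$
The coefficients of this series are polynomials in $W$ and in finitely many algebraic functions of $L$.

Now replace each series $\hat F_\kappa$ occurring in $Q$ by the function $F_\kappa$. By Proposition 2, if $L_0$ and $C_0$ are large, the left side becomes $W+O(|x|^{1/2})$ for $|W|\le1$, and its $\bar\hbar$-derivative is exponentially small. It has a unique small zero $W$. By the implicit function theorem, $Z=Z^0+x^JW$ has all the stated properties. $\square$

We fix $\hat Z$ and $Z(\hbar,L)$, and substitute them for $Z$ from now on. Put
$$
\delta_2=\min(\delta,\delta_1)/5.
$$
It is essential that this constant does not depend on the values of $\lambda$ and the twists used below.

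Let $\lambda\in\mathcal U$ lie off $\Sigma$, let $\kappa$ be any integer, and let $r$ be a twist. We say that $(\kappa,r)$ is *degenerate at $\lambda$* if $\hat F_\kappa=0$ for the data of $\lambda$ twisted by $r$. Equivalently, $\mathbf p\hat R$ satisfies (3.3) for some nonzero polynomial row $\mathbf p$ over $\mathbb K$. Thus:

- $(\kappa(\lambda),1)$ is degenerate at every $\lambda\in K$;
- $(0,r)$ is never degenerate.

For a divisor $\mathfrak d=\sum d_t[t]$ on $\mathbb C\setminus\mathcal A$, put
$$
r_{\mathfrak d}=\prod(z-t)^{d_t},\qquad(\kappa,r)+\mathfrak d=(\kappa+\deg\mathfrak d,\ r\,r_{\mathfrak d}).
$$

### 4.2. The Stokes phenomenon

Let $\lambda\notin\Sigma$ be close to a point of $\mathcal V$. Then the zeros of $f_k^\pm-\lambda$ in $|s|\le\delta$ are simple and lie in $|s|<\delta/2$. None is common to $f_k^+-\lambda$ and $f_k^--\lambda$. Fix a twist $r$, a direction $\theta\in\mathbb R$ and an integer $N$.

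We let $n$ be a large complex number and set
$$
\hbar=1/n,\qquad L=\log n+\pi iN .
$$
With the functions (2.4) formed from the twisted data, the weights become
$$
w_k^{\rm i}=Z_kn^{2b_k}e^{ns}\,\omega_k^{\rm i}\Big(\frac{\rho_k}{\rho_k(0)}\Big)^{-N},\qquad
w_k^{\rm e}=Z_k^{-1}n^{-2b_k}e^{-ns}\,\omega_k^{\rm e}\Big(\frac{\rho_k}{\rho_k(0)}\Big)^{N}.\tag{4.1}
$$
They are meromorphic over $0<|s|\le\delta$. Changing $N$ changes their poles, but it does not change the formal series $\hat R$ in $(\hbar,L)$.

Call the zeros of $f_k^\pm-\lambda$ and the zeros and poles of $r$ in these discs *exceptional points*. Choose $\varepsilon$, $\delta'\in(\delta/2,\delta)$ and $\eta\in(0,1/10)$ so that no exceptional point has $|s|\le2\varepsilon$, or $|s|=\delta'$, or $0<|\arg(\pm s)-\theta|\le3\eta$.

Put $\theta_\pm=\theta\pm2\eta$. For a small $\eta'>0$, consider the sector
$$
|\arg n+\theta_\pm|\le\pi/2-\eta'.\tag{4.2}
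$$
Let $\theta'$ be the point of $[\theta_\pm-\eta,\theta_\pm+\eta]$ nearest to $-\arg n$. The contour $\Gamma^\pm$ consists of four pieces:

- the segment from $0$ to radius $\varepsilon$ in the direction $-\arg n$;
- the arc of $|s|=\varepsilon$ from there to the angle $\theta'$;
- the radial segment from there to radius $\delta'$;
- the arc of $|s|=\delta'$ from there to the angle $\theta_\pm$.

Let $R^\pm$ solve (R1)–(R3) with $\chi\equiv1$, where now $w_k^{\rm e}$ is carried by $\Gamma^\pm$ and $w_k^{\rm i}$ by $-\Gamma^\pm$. Logarithmic singularities are allowed at the free ends.

The jumps of $R^\pm R^{-1}$ lie in $|s|\ge\varepsilon/2$. On that part of $\Gamma^\pm$ we have $\operatorname{Re}(ns)\ge c|n|$, except on the last arc, where $\operatorname{Re}(ns)\ge\delta'\operatorname{Re}(ne^{i\theta_\pm})$. So $R^\pm$ exists for large $n$ in (4.2), and away from the contours
$$
R^\pm-R=O\big(e^{-c|n|}+|n|^Ce^{-\delta'\operatorname{Re}(ne^{i\theta_\pm})}\big),\tag{4.3}
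$$
with $c$ independent of $\eta'$.

Moving a contour changes the solution only in the region swept out, so the contours can be kept fixed locally in $n$. Therefore $R^\pm$ is holomorphic in $(n,Z)$ near $z=\infty$ and near the exceptional points on the rays $\arg(\pm s)=\theta$.

The next lemma is a form of the relative Watson lemma of Malgrange and Ramis [9].

**Lemma 4.** *Let $H$ be a polynomial in $n^{\pm1/l}$, in $Z^{\pm1}$, and in the Taylor coefficients of $R$ at $\infty$ and at the exceptional points on these two rays. Let $H^\pm$ be obtained by replacing $R$ with $R^\pm$. If $\hat H=0$, then $H^\pm=O(e^{-\delta_2|n|})$ on the ray $\arg n=-\theta$.*

*Proof.* Fix $L$ and regard $H$ as a function of $x=\hbar^{1/l}$ in a punctured disc. It vanishes to infinite order at $0$. Uniformly in $L$, we have $H=O(|x|^{-C})$ and $\bar\partial H=O(e^{-c/|x|^l})$. Apply the Cauchy–Pompeiu formula to $H/x^j$ in the disc of radius $2|x|$. It gives
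$$
|H(x)|\le C2^{-j}|x|^{-C}+C|x|^j\sup_{|y|\le2|x|}|y|^{-j}e^{-c/|y|^l}.
$$
Taking $j=\lfloor c(2|x|)^{-l}\rfloor$, we find $H=O(e^{-c'|n|})$ for some $c'>0$.

By this bound and (4.3), the function $H^\pm\exp(2\delta_2ne^{i\theta_\pm})$ is bounded on the two sides of the sector (4.2), provided $\eta'$ is small. Inside the sector it has exponential type. Its $\bar n$-derivative decays exponentially, by Lemma 3 and because $2\delta_2<\delta_1$.

Subtract the Cauchy transform of this derivative, which is bounded. The sector has opening less than $\pi$, so the Phragmén–Lindelöf principle shows that the function is bounded in it for large $|n|$. Since $2\cos2\eta>1$, the assertion follows. $\square$

Let $\mathcal T$ be the set of points $t=a_ke^{s_t}$, $|s_t|\le\delta$, of the following two kinds.

- $f_k^+(s_t)=\lambda$ and $\arg s_t=\theta$. We put $\sigma_t=1$ and let $\mu_t\in\mathbb Z$ be the order of the pole of $\omega_k^{\rm e}$ at $s_t$, on the sheet $\arg s=\theta$.
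- $f_k^-(s_t)=\lambda$ and $\arg(-s_t)=\theta$. We put $\sigma_t=-1$ and let $\mu_t\in\mathbb Z$ be the order of the pole of $\omega_k^{\rm i}$ at $s_t$, on the sheet $\arg(-s)=\theta$.

Adding $\sigma_t[t]$ to $(\kappa,r)$ lowers $\mu_t$ by $2$.

**Proposition 4.** *Let $(\kappa,r)$ be degenerate at $\lambda$, and let $N_0\in\mathbb Z$.*

1. *If $M_t=\max(\mu_t+N_0,0)$ and $\sum_{\mathcal T}M_t|s_t|<\delta_2$, then $(\kappa,r)+\sum_{\mathcal T}\sigma_tM_t[t]$ is degenerate at $\lambda$.*
2. *If $M_t=\max(2-\mu_t+N_0,0)$ and $\sum_{\mathcal T}M_t|s_t|<\delta_2$, then $(\kappa,r)-\sum_{\mathcal T}\sigma_tM_t[t]$ is degenerate at $\lambda$.*

*Proof.* We prove part 1 in four steps. We may assume that some $M_t$ is positive. Take $\arg n=-\theta$ and $N$ large and positive.

Let $w$ stand for $w^{\rm e}_k$ near the ray $\arg s=\theta$ and for $w_k^{\rm i}$ near the opposite ray. Let $\mathcal P$ consist of $\mathcal T$ together with those exceptional points on the two rays, with $|s|<\delta'$, at which $\rho_k\ne0,\infty$. All poles of $w$ on these parts of the rays lie in $\mathcal P$. By (4.1), near $t\in\mathcal T$,
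$$
w=(Z_kn^{2b_k}e^{ns})^{\mp1}(s-s_t)^{-\mu_t-N}\psi_t(s)^N g_t(s),\tag{4.4}
$$
where $\psi_t$ and $g_t$ are holomorphic and nonzero. Near the other points of $\mathcal P$ the same formula holds with a power of $s-s_t$ that does not depend on $N$.

*Step 1: comparison of $R^+$ and $R^-$.* Deform $\pm\Gamma^+$ into $\pm\Gamma^-$. This leaves arcs of $|s|=\delta'$, whose effect is $O(e^{-\delta_2|n|})$, and small circles around the points of $\mathcal P$.

On the circles carrying $w^{\rm e}$, let $\mathbf c$ be the first column of $R^-$ and $\mathbf d$ the second row of $(R^-)^{-1}$. On those carrying $w^{\rm i}$, take the second column and the first row. In both cases $\mathbf d\mathbf c=0$. With suitable orientations, the row solutions of the problem with the circles added have the form $\varphi R^-$, where
$$
\varphi(z)=\mathbf p(z)+\frac1{2\pi i}\oint\frac{w(y)\xi(y)\mathbf d(y)}{y-z}\,dy,\qquad \xi=\varphi\mathbf c.\tag{4.5}
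$$
The kernel $\mathbf d(y)\mathbf c(z)/(y-z)$ is holomorphic, so $\xi$ is holomorphic inside the circles.

Let $\Delta$ be the Fredholm determinant of the system
$$
\xi-\varphi\mathbf c=0,\qquad\mathcal L_\kappa(\varphi R^-)=0
$$
for the unknowns $\xi$ and $\mathbf p$, $\deg\mathbf p<|\kappa|$. The weight $w$ is exponentially small on the circles. Eliminating $\xi$ therefore gives
$$
\Delta=(1+o(1))F_\kappa^++O(e^{-\delta_2|n|}).
$$
Since $(\kappa,r)$ is degenerate, Lemma 4 yields
$$
\Delta=O(e^{-\delta_2|n|}).\tag{4.6}
$$

*Step 2: expansion of $\Delta$.* The Fredholm expansion reads $\Delta=\sum_j\Delta_j$, where $j=(j_t)_{t\in\mathcal P}$ and $\Delta_j$ is a multiple integral with $j_t$ variables on the circle around $t$. The integrand is $\prod w(y_i)$ times a holomorphic function. The Taylor coefficients of this function are fixed polynomials in those of $R^-$. A pole of order $\mu$ gives an operator of rank at most $\mu$. So $\Delta_j=0$ whenever some positive $j_t$ exceeds the order of the pole at $t$.

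Put
$$
\Xi(j)=\sum_{\mathcal P}j_t|s_t|,\qquad J(j)=\sum_{\mathcal T}j_t,\qquad \mu^*=\max_{\mathcal T}\mu_t .
$$
For holomorphic $g$, the residue of $e^{\mp ns}(s-s_t)^{-\mu_t-N}\psi_t^Ng$ at $s_t$ is
$$
e^{-|n||s_t|}\frac{(\mp n)^{N}}{(N+\mu^*)!}\sum_{i\ge0}(\mp n)^{\mu_t-1-i}\,\frac{(N+\mu^*)!}{(N+\mu_t-1-i)!}\,\frac{(\psi_t^Ng)^{(i)}(s_t)}{i!}.
$$
The ratio of factorials inside the sum is a polynomial in $N$. Read in this way, the formula is valid for all $N\ge-\mu^*$. Hence
$$
\Delta_j=e^{-|n|\Xi(j)}\,n^{\alpha(j)}\Big(\frac{n^N}{(N+\mu^*)!}\Big)^{J(j)}H^-_{j,N},
$$
where $\alpha(j)$ is an integer combination of the $2b_k$, and $H_{j,N}$ is as in Lemma 4. The series $\hat H_{j,N}\in\mathbb K$ has two properties:

- its order in $\hbar$ is bounded below independently of $N$;
- for $N\ge-\mu^*$, each of its coefficients is an exponential polynomial in $N$, that is, a finite combination of terms $N^ic^N$ with $c\neq0$.

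*Step 3: separation of the terms.* Fix $N$. Group the terms according to $\Xi(j)$ and to the class of $\alpha(j)$ modulo $l^{-1}\mathbb Z$. We claim that every group with $\Xi<\delta_2$ has zero formal series.

Argue by induction on $\Xi$. By Lemma 4, the groups with smaller $\Xi$ contribute $O(|n|^Ce^{-\delta_2|n|})$. So by (4.6), the total coefficient of $e^{-|n|\Xi}$ is $O(|n|^{-\infty})$. Expansions in the functions $n^\alpha L^\gamma$, with $\alpha\in\mathbb C$ and $\gamma\in\mathbb Q$, are unique. This proves the claim.

Thus, for each such group and all large $N$,
$$
\sum_J\Big(\frac{n^N}{(N+\mu^*)!}\Big)^J\ \sum_{J(j)=J}n^{\alpha(j)}\hat H_{j,N}=0 .
$$
The finite set of indices $j$ here does not depend on $N$.

Suppose some inner sum is not identically zero in $N$, and take the largest such $J$. One of its coefficients is a nonzero exponential polynomial, so it is nonzero for arbitrarily large $N$. For large $N$, the corresponding power of $n$ is higher than every power coming from smaller $J$. This is a contradiction. Hence all inner sums vanish for every $N\ge-\mu^*$.

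Now set $N=N_0$, $\Xi=\sum M_t|s_t|$ and $J=\sum M_t$. Terms with $j_t>M_t$ for some $t\in\mathcal T$ vanish. The only remaining index has $j_t=M_t$ on $\mathcal T$, and therefore $j_t=0$ elsewhere. For this index, $\hat H_{j,N_0}=0$.

*Step 4: interpretation.* This term is the part of top degree in $w$ of the determinant formed with the circles around $\mathcal T$ alone. Replace $w\xi$ in (4.5) by arbitrary principal parts of order at most $M_t$. Up to a nonzero factor, our term is the determinant of the following conditions on these principal parts and on $\mathbf p$:
$$
\varphi\mathbf c=O\big((z-t)^{M_t}\big)\ \ (t\in\mathcal T),\qquad\mathcal L_\kappa(\varphi R^-)=0 .
$$
Its formal series vanishes. So there is a nonzero rational row $\varphi$ over $\mathbb K$, with poles of order at most $M_t$ at the points $t\in\mathcal T$, that satisfies these conditions for $\hat R$.

Put $\mathfrak d=\sum\sigma_tM_t[t]$. The row $\varphi\hat R\operatorname{diag}(r_{\mathfrak d}^{-1},r_{\mathfrak d})$ is regular at each $t\in\mathcal T$, and it satisfies (3.3) with $\kappa+\deg\mathfrak d$ in place of $\kappa$.

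Let $R'$ solve (R1)–(R3) for the twist $rr_{\mathfrak d}$. The matrix $Q=R'\operatorname{diag}(r_{\mathfrak d},r_{\mathfrak d}^{-1})R^{-1}$ has no jumps, and its singularities at $\mathcal A$ are removable. It is thus rational, with determinant $1$ and with poles only in $\mathcal T\cup\{\infty\}$. Consequently
$$
\mathbf p'=\varphi\hat Q^{-1}=\varphi\hat R\operatorname{diag}(r_{\mathfrak d}^{-1},r_{\mathfrak d})(\hat R')^{-1}
$$
is a nonzero polynomial row. This shows that $(\kappa,r)+\mathfrak d$ is degenerate, and proves part 1.

For part 2, use the direction $\theta+\pi$ and replace $N$ by $-N$. The poles of growing order again form the set $\mathcal T$, with the roles of $w^{\rm e}$ and $w^{\rm i}$ interchanged. By (2.4), the product of the branch of $\omega$ used at $t$ for $\theta$ and the branch used for $\theta+\pi$ is $(\rho_k^{\sigma_t}-1)^2$. This has a double pole at $t$. So $\mu_t$ is replaced by $2-\mu_t$, and the same proof applies. $\square$

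### 4.3. Transport in $\lambda$

Proposition 4 is useful only when the zeros of $f-\lambda$ are close to $\mathcal A$, that is, when $\lambda$ is close to $\mathcal V$. We cannot get there from $K$ by analytic continuation. The twists in Lemma 2 involve local inverses of $f$, and these need not continue. We use algebraic conjugation instead.

Let $\Lambda(\lambda)$ be the group of divisors $\mathfrak d$ with the following property: for all $\kappa$ and $r$, the pair $(\kappa,r)$ is degenerate at $\lambda$ if and only if $(\kappa,r)+\mathfrak d$ is. Below, *generic* means outside $\Sigma$ and outside a countable set.

**Lemma 5.** *Let finitely many functions $t_i(\lambda)$ be continued analytically along a path in $\mathcal U$. For generic $\lambda$ and $\lambda'$ near its two ends, there is a field automorphism $\vartheta$ of $\mathbb C$ that fixes every $a_k$ and satisfies*
$$
\vartheta\, t_i(\lambda)=t_i(\lambda'),\qquad\vartheta\Lambda(\lambda)=\Lambda(\lambda').
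$$
*If the $t_i$ are holomorphic in a domain disjoint from $\Sigma$, this holds for any two generic points of that domain. In that case, moreover, $(\kappa,r)$ is degenerate at $\lambda$ if and only if $(\kappa,\vartheta r)$ is degenerate at $\lambda'$.*

*Proof.* Let $k_0\subset\mathbb C$ be a countable field containing $\mathcal A$ and the Puiseux coefficients of all coefficients of $\hat Z$. By Proposition 2, degeneracy of $(\kappa,r)$ is a countable system of polynomial equations over $k_0$. The variables are the Taylor coefficients of $r^{\pm1}$ at $\mathcal A$ and countably many numbers determined by the data.

In a domain disjoint from $\Sigma$, these numbers are holomorphic functions of $\lambda$. Together with the $t_i$ they generate a countable integral domain over $k_0$. Outside a countable set of $\lambda$, evaluation embeds this ring in $\mathbb C$. Any two embeddings of a countable field in $\mathbb C$ differ by an automorphism of $\mathbb C$. This automorphism preserves the equations, which proves the second assertion.

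For a general path, take a finite chain of discs as in Lemma 2, and choose generic points in consecutive overlaps. In each disc, apply the same argument to the data supplied by Lemma 2. The group $\Lambda$ does not change when the data are twisted, so the composition of the resulting automorphisms has the required properties. $\square$

Let $v\in\mathcal V$. The set $\Sigma$ is a finite union of analytic arcs and points, so some short open segment ending at $v$ misses $\Sigma$. Let $W$ be a thin simply connected neighborhood of this segment in $\mathbb C\setminus\Sigma$, lifted to $\mathcal U$ in any way.

On $W$, the zeros of the functions $f_k^\pm-\lambda$ in $|s|\le\delta$ form finitely many holomorphic branches $s_i(\lambda)$, which tend to $0$ as $\lambda\to v$. Let $t_i(\lambda)$ be the corresponding points of the $z$-plane, and let $\sigma_i=\pm1$ be the sign of the germ. Put two branches in the same *class* if $\sigma_is_i/(\sigma_js_j)$ is a positive constant. For a set $\mathcal T$ of branches, put
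$$
\mathfrak d(\mathcal T)=\sum_{i\in\mathcal T}\sigma_i[t_i(\lambda)].
$$

**Lemma 6.** *Let $\mathcal T$ be a class.*

1. *$\mathfrak d(\mathcal T)\in\Lambda(\lambda)$ for generic $\lambda\in W$.*
2. *Let $\mathcal T'\subset\mathcal T$. Suppose that $\mathfrak d(\mathcal T')+\mathfrak e\in\Lambda(\lambda)$ for generic $\lambda\in W$, where the points of $\mathfrak e$ are holomorphic in $\lambda$ and stay away from $\mathcal A$ as $\lambda\to v$. Then $\mathfrak d(\mathcal T')\in\Lambda(\lambda)$ for generic $\lambda\in W$.*

*Proof.* Let $(\kappa,r)$ be degenerate at a generic $\lambda$. By Lemma 5 we may move $\lambda$ as close to $v$ as we wish without changing the degree of $r$. We may also arrange that no non-constant ratio $s_i/s_j$ is real at the new point. Then $\mathcal T$ is exactly the set in Proposition 4 for a suitable $\theta\in[0,2\pi)$.

The numbers $|\mu_t|$ are bounded in terms of the degree of $r$, and so are all the $M_t$ below. We may therefore assume that the size condition of Proposition 4 holds each time we use it.

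Apply part 1 of that proposition with $M_t=\mu_t+c$, where $c=\max|\mu_t|+2$. The new orders are $\mu_t'=-\mu_t-2c$. Since $2-\mu_t'-M_t$ does not depend on $t$, we can next apply part 2 with multiplicities $M_t\mp1$. The net effect is to add $\pm\mathfrak d(\mathcal T)$. This proves assertion 1.

For assertion 2, put $\mathfrak d'=\mathfrak d(\mathcal T')+\mathfrak e$ and let $j$ be a large integer. Subtracting $j\mathfrak d'$ preserves degeneracy. It raises $\mu_t$ by $2j$ on $\mathcal T'$ and leaves $\mu_t$ unchanged on $\mathcal T\setminus\mathcal T'$. Part 1 of Proposition 4, with $N_0=c-2j$, now has $M_t=\mu_t+c$ on $\mathcal T'$ and $M_t=0$ elsewhere. Apply it, and add $j\mathfrak d'$ back.

In the same way, add $j\mathfrak d'$, apply part 2 with multiplicities $M_t\mp1$ on $\mathcal T'$ and $0$ elsewhere, and subtract $j\mathfrak d'$. The net effect of all these steps is to add $\pm\mathfrak d(\mathcal T')$. $\square$

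### 4.4. Proofs of the main results

*Proof of Theorem 2.* The upper bound is in Lemma 1. Suppose the lower bound fails. We show that $\kappa(\lambda)$ is the degree of some $\mathfrak d\in\Lambda(\lambda)$ for generic $\lambda\in K$. Then $(\kappa(\lambda),1)-\mathfrak d$ is a degenerate pair with first entry $0$, which is impossible.

Call two arcs of $\mathbb T\setminus\mathcal A$ *equivalent* if an affine change of the angle maps one onto the other and preserves $f$. By (2.2), equivalent arcs have equal or opposite $\kappa_I$, according as the change preserves or reverses orientation. Arcs on which $f$ is constant have $\kappa_I=0$.

Let $I$ be an arc on which $f$ is not constant, starting at $a_k$, and put $g(x)=f_k^+(ix)$. List all paths
$$
t_j(x)=a_{k_j}e^{ic_jx},\qquad 0\le x\le x_j,\quad c_j\in\mathbb R\setminus\{0\},
$$
that traverse exactly one arc of $\mathbb T\setminus\mathcal A$ and satisfy $f(t_j(x))=g(x)$ for small $x>0$. There is at most one such path for each starting point and direction. Put $\sigma_j=\operatorname{sign}c_j$.

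The function $g$ continues analytically to a neighborhood of $[0,\max x_j]$, and $f(t_j(x))=g(x)$ for $0<x<x_j$. We put $\lambda=g(x)$ and let $x$ move in this neighborhood. We avoid the critical points of $g$ and the preimages of $\mathcal V$, and lift $\lambda$ to $\mathcal U$.

Near $x=0$ the points $t_j(x)$ form exactly one class of branches. By Lemma 6, $\sum_j\sigma_j[t_j(x)]\in\Lambda(\lambda)$ generically.

We now treat the distinct values $y$ among the $x_j$ in increasing order. Suppose we know that
$$
\sum_{x_j\ge y}\sigma_j[t_j(x)]\in\Lambda(\lambda).
$$
By Lemma 5 this remains true for generic $x$ near $y$, where $\lambda$ is near $g(y)\in\mathcal V$. There the points with $x_j>y$ stay away from $\mathcal A$. A point with $x_j=y$ lies near the far end of its arc, has local coordinate $ic_j(x-y)$, and is a branch of sign $-\sigma_j$. These branches are distinct and lie in one class. So Lemma 6 gives
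$$
\sum_{x_j=y}\sigma_j[t_j(x)]\in\Lambda(\lambda).\tag{4.7}
$$
Subtracting (4.7), we pass to the next value of $y$.

Take for $y$ the length of $I$, and let $d_I$ be the degree of the divisor (4.7). By Lemma 5, $d_I$ is the degree of an element of $\Lambda(\lambda)$ for generic $\lambda\in K$.

The paths with $x_j=y$ traverse exactly the arcs equivalent to $I$. Each such arc is traversed once, unless $f$ is invariant under the reversal of $I$. In that case $\kappa_{I'}=0$ for every arc $I'$ equivalent to $I$. In both cases
$$
\sum_{I'\text{ equivalent to }I}\kappa_{I'}=d_I\,\kappa_I .
$$
Summing over the equivalence classes of arcs, we see that $\kappa(\lambda)$ is an integer combination of the $d_I$. This is the required contradiction. $\square$

*Proof of Theorem 1.* We follow Widom's potential-theoretic argument [15]. The normalized eigenvalue counting measures are supported in a fixed disc. Let $\mu$ be a weak limit along a subsequence. Along it, $n^{-1}\log|\mathcal D_n|$ converges in $L^1_{\rm loc}$ to $u(\lambda)=\int\log|\lambda-z|\,d\mu(z)$.

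Off $\Sigma$, the function $\log G$ is harmonic. By Theorem 2 and Hartogs' lemma, the subharmonic function $u-\log G$ has maximum $0$ on every closed disc disjoint from $\Sigma$. By the maximum principle it vanishes off $\Sigma$. Since $\Sigma$ has zero area, $u=\log G$ almost everywhere. Taking Laplacians shows that $\mu$ is the image of $d\theta/2\pi$ under $f$. $\square$

*Proof of Corollaries 1 and 2.* On a disc disjoint from $\Sigma$ we can write $G=|g|$, with $g$ holomorphic and non-vanishing. Theorem 2 and Jensen's formula, applied to $\mathcal D_n/g^n$, show that a smaller concentric disc contains $O(\log n)$ zeros. Corollary 1 follows by compactness, since the eigenvalues are uniformly bounded.

Divide out these zeros and apply Harnack's inequality. On a still smaller disc this gives
$$
|\mathcal D_n(\lambda)|/G(\lambda)^n\ge n^{-C}\prod|\lambda-\lambda_{n,j}|,
$$
where the product runs over the same $O(\log n)$ zeros. So Corollary 2 holds at $\lambda$ unless, for every $M$, the point $\lambda$ lies within $n^{-M}$ of one of these zeros for infinitely many $n$. The set of such points has Hausdorff dimension at most $1/M$ for every $M$. $\square$

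## References

1. E. L. Basor and K. E. Morrison, The Fisher–Hartwig conjecture and Toeplitz eigenvalues, *Linear Algebra Appl.* 202 (1994).
2. S. Bosch, U. Güntzer and R. Remmert, *Non-Archimedean Analysis*, Springer, 1984.
3. A. Böttcher and B. Silbermann, *Introduction to Large Truncated Toeplitz Matrices*, Springer, 1999; see also [7].
4. P. Deift, A. Its and I. Krasovsky, Asymptotics of Toeplitz, Hankel, and Toeplitz+Hankel determinants with Fisher–Hartwig singularities, *Ann. of Math.* 174 (2011).
5. P. Deift, A. Its and I. Krasovsky, Eigenvalues of Toeplitz matrices in the bulk of the spectrum, *Bull. Inst. Math. Acad. Sin. (N.S.)* 7 (2012).
6. A. Its and I. Krasovsky, Hankel determinant and orthogonal polynomials for the Gaussian weight with a jump, *Contemp. Math.* 458 (2008).
7. I. C. Gohberg and I. A. Feldman, *Convolution Equations and Projection Methods for Their Solution*, Amer. Math. Soc., 1974.
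8. R. A. Libby, Spectral asymptotics for Toeplitz matrices having certain piecewise continuous symbols, arXiv:1807.01441.
9. B. Malgrange and J.-P. Ramis, Fonctions multisommables, *Ann. Inst. Fourier* 42 (1992).
10. A. Martínez-Finkelshtein, K. T.-R. McLaughlin and E. B. Saff, Asymptotics of orthogonal polynomials with respect to an analytic weight with algebraic singularities on the circle, *Int. Math. Res. Not.* (2006).
11. E. Miña-Díaz, On the asymptotic behavior of Faber polynomials for domains with piecewise analytic boundary, *Constr. Approx.* 29 (2009).
12. F. W. J. Olver et al. (eds.), *NIST Handbook of Mathematical Functions*, Cambridge Univ. Press, 2010.
13. P. Schmidt and F. Spitzer, The Toeplitz matrices of an arbitrary Laurent polynomial, *Math. Scand.* 8 (1960).
14. P. Tilli, Some results on complex Toeplitz eigenvalues, *J. Math. Anal. Appl.* 239 (1999).
15. H. Widom, Eigenvalue distribution of nonselfadjoint Toeplitz matrices and the asymptotics of Toeplitz determinants in the case of nonvanishing index, *Oper. Theory Adv. Appl.* 48 (1990).
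16. H. Widom, Eigenvalue distribution for nonselfadjoint Toeplitz matrices, *Oper. Theory Adv. Appl.* 71 (1994).
17. A. J. Wilkie, Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function, *J. Amer. Math. Soc.* 9 (1996).
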